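\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Continuants and Falicov--Kimball ground states]{Continuants and ground
states of the Falicov--Kimball model in dimension two and higher}
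\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Falicov--Kimball model describes quantum electrons that hop on a lattice and
are attracted to classical ions. It is one of the simplest models in which a
crystal forms, and its basic problem is to find the arrangements of the ions
that have the least energy.

We prove a conjecture of Haller and Kennedy: on the square lattice, at strong
coupling and at every rational density between $1/3$ and $1/2$, the ions of a
neutral ground state form diagonal stripes spaced according to a Christoffel
word. Our result holds in every dimension $d\ge2$ and for all densities in
$[1/3,2/3]$ at once, with a bound on the coupling that depends only on $d$. It
yields quasiperiodic ground states and a complete devil's staircase. The proof
rests on a replacement argument for continuants, which Rabideau and Schiffler
used to order the Markov numbers.
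\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article settles a conjecture from \cite{HK} on the ground states of the
Falicov--Kimball model.

\begin{definition}
Let $U>0$, $L\ge3$ and $\Lambda=(\ZZ/L\ZZ)^d$. An \emph{ion configuration} is a
function $W\colon\Lambda\to\{0,1\}$, which we also regard as an $L$-periodic
function on $\ZZ^d$. It has $|W|=\sum_{x\in\Lambda}W_x$ ions and \emph{density}
$|W|/L^d$. Its \emph{energy} $E(W)$ is the sum of the $|W|$ lowest eigenvalues of
the operator
\[(h_W\psi)(x)=-\sum_{y:\,|y-x|=1}\psi(y)-UW_x\psi(x)\]
on $\ell^2(\Lambda)$. A \emph{ground state} is a configuration of least energy
among those of its density.
\end{definition}

Thus $E(W)$ is the least energy of $|W|$ spinless electrons in the field of the
ions. The numbers of electrons and ions agree, so this is the neutral model. The
ions do not interact directly, and any order among them is caused by the
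electrons. Surveys can be found in \cite{G,GU}.

At density $1/2$ the ground states are the checkerboards, for even $L$ and in
every dimension \cite{BS,KL}. All other results that we recall concern large
$U$. For $d=2$, the ground states of density $1/3$, $1/4$ and $1/5$ were found
in \cite{GJL,K1}. For $d=1$, Lemberger \cite{Le} proved that at density $p/q$ the
ions are spread out as evenly as possible, provided that $U$ exceeds a bound that
grows with $q$. His configurations are the words $c^{\rho,\theta}$ with letters
\[c^{\rho,\theta}_i=\lfloor i\rho+\theta\rfloor-\lfloor (i-1)\rho+\theta\rfloor
\qquad(i\in\ZZ,\ 0\le\theta<1).\]
For rational $\rho$ these are the periodic repetitions of a Christoffel word, and
for irrational $\rho$ they are Sturmian words. Let
$\mathcal D=\{\sigma\in\{\pm1\}^d:\sigma_1=1\}$ be the set of diagonal
directions. For $\sigma\in\mathcal D$, we call
\begin{equation}\label{eq layers}
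W_x=c^{\rho,\theta}_{\sigma\cdot x}
\end{equation}
a configuration of \emph{balanced layers} of density $\rho$.

Haller and Kennedy \cite{HK} proved the following statement for
$1/3\le p/q\le2/5$, and they conjectured that it holds up to $1/2$.

\begin{conjecture}[Haller--Kennedy]\label{conj}
Let $d=2$ and $1/3\le p/q\le1/2$. If $U$ is large enough in terms of $q$, and $L$
is a multiple of $4q$, then the ground states of density $p/q$ are the
configurations of balanced layers.
\end{conjecture}

\begin{example}
The simplest density that is not covered by \cite{HK,KL} is $3/7$. Its
Christoffel word is $0010101$, and the conjectured ground state repeats the
following block.
\[\begin{array}{ccccccc}
\bullet&\cdot&\cdot&\bullet&\cdot&\bullet&\cdot\\[-3pt]
\cdot&\bullet&\cdot&\cdot&\bullet&\cdot&\bullet\\[-3pt]
\bullet&\cdot&\bullet&\cdot&\cdot&\bullet&\cdot\\[-3pt]
\cdot&\bullet&\cdot&\bullet&\cdot&\cdot&\bullet\\[-3pt]
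\bullet&\cdot&\bullet&\cdot&\bullet&\cdot&\cdot\\[-3pt]
\cdot&\bullet&\cdot&\bullet&\cdot&\bullet&\cdot\\[-3pt]
\cdot&\cdot&\bullet&\cdot&\bullet&\cdot&\bullet
\end{array}\]
\end{example}

\begin{remark}
Some restriction on the density is necessary. For $d=2$, Kennedy \cite{K2} showed
that the ground state separates into two phases at all densities in $(1/5,1/4)$
other than $2/9$. For $d=3$, it is noted in \cite{HK} that nothing is known
except at density $1/2$, and we know of no later result that identifies the
ground states at another density in $(0,1)$.
\end{remark}

There are two reasons to go beyond Conjecture \ref{conj}. The first is the
physical dimension $d=3$. The second is that a bound on $U$ which grows with $q$
exhibits only finitely many phases at each given $U$. The density is expected to
be a devil's staircase as a function of the chemical potential. This was argued
for $d=1$ from leading order expansions in \cite{MHY}, and proving the staircase
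structure is one of the open problems listed in \cite{G}. Our main result
addresses both points.

\begin{thm}\label{main}
For every $d\ge2$ there is a constant $U_d$ with the following property. Let
$U\ge U_d$ and $L\ge5$, and let $\rho\in[1/3,2/3]$ be such that $\rho L$ is an
integer. Then the ground states of density $\rho$ are exactly the configurations
of balanced layers. In particular, Conjecture \ref{conj} is true.
\end{thm}

Since $U_d$ does not depend on the density, we can pass to irrational densities.
A \emph{state} is a translation invariant probability measure $\PP$ on
$\{0,1\}^{\ZZ^d}$. Its density is $\rho(\PP)=\PP(W_0=1)$, and its energy
$E(\PP)$ is the limit of $L^{-d}\int E(W|_{[0,L)^d})\,d\PP$ as $L\to\infty$. Let
$\St_\rho$ be the law of $c^{\rho,\theta}$ and let $\St_\rho^\sigma$ be the law of
\eqref{eq layers}, with $\theta$ uniform in $[0,1)$. By symmetry,
$e(\rho)=E(\St_\rho^\sigma)$ does not depend on $\sigma$.

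\begin{thm}\label{main2}
Let $d\ge2$ and $U\ge U_d$.
\begin{itemize}
\item[(a)] For every real $\rho\in[1/3,2/3]$, the states of density $\rho$ and
least energy are the convex combinations of the states $\St_\rho^\sigma$,
$\sigma\in\mathcal D$.
\item[(b)] The function $e$ is strictly convex on $[1/3,2/3]$. For
$e'_+(1/3)\le\mu\le e'_-(2/3)$, all states that minimize $E(\PP)-\mu\rho(\PP)$
have the same density $\rho(\mu)$. The function $\rho(\mu)$ is continuous,
nondecreasing and onto $[1/3,2/3]$.
\item[(c)] This function is a complete devil's staircase. It takes each rational
value in $(1/3,2/3)$ on an interval of positive length, and the set of $\mu$ for
which $\rho(\mu)$ is irrational has Hausdorff dimension zero.
\end{itemize}
\end{thm}

Here $\mu$ is the sum of the chemical potentials of the electrons and the ions,
when the former lies in the spectral gap $(-U+2d,-2d)$; see \cite{GU}. When
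$\rho(\mu)$ is irrational, every minimizing state is quasiperiodic. We do not
try to optimize $U_d$, and we do not treat positive temperature.

The method comes from the proof of the fixed numerator conjecture for Markov
numbers by Rabideau and Schiffler \cite{RS}. They write a Markov number as a
continuant along a Christoffel path, compute the effect of a local replacement
exactly, and find its sign by comparing the reversal of the segment before the
replacement with the segment after it. Related exchanges appear in \cite{LPTV},
and the comparison goes back to Markov; see \cite{Re}. The characteristic
polynomial of a chain of ions is also made of continuants. However, their entries
depend on the spectral parameter and have no fixed sign, and we need to compare
sums of roots rather than values.

The proof has three main steps.

Theorem \ref{thm roots} shows that a replacement of $01$ by $10$ increases the
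sum of the large roots, whatever the rest of the word is. To see this we
integrate along a path in the complex plane on which the quotient of the two
polynomials is real and greater than one.

Theorem \ref{thm layered} deduces that such replacements lower the energy of a
layered configuration in $\ZZ^d$, until its layers are balanced.

Theorem \ref{thm key} shows that each local departure from a layered
configuration costs energy of order $U^{-3}$. For $d=2$, the fact that the fourth
order in $1/U$ selects stripes is due to Kennedy \cite{K1} and Watson \cite{Wa},
and the idea of cutting a configuration into one-dimensional pieces is from
\cite{HK}. Their strips are chosen according to the local direction of the
stripes, which is undefined in a region of checkerboard. We cut along a fixed
coordinate axis instead, so that no direction has to be chosen.

Section \ref{sect basic} collects the facts on continuants that we need, and
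Section \ref{sect roots} proves the theorem on their roots. Section
\ref{sect ions} studies the energy of ion configurations, in particular of the
layered ones. Theorems \ref{main} and \ref{main2} are proved in Section
\ref{sect proof}.

\section{Basic properties of continuants}\label{sect basic}

All words are written in the letters $0$ and $1$. A word $w$ has length $|w|$, it
contains $|w|_0$ zeros and $|w|_1$ ones, and its reversal is $\tilde w$. As in
\cite{RS}, we write ${}^-w$ and $w^-$ for $w$ without its first and its last
letter, respectively.

Fix real numbers $u\ge200$ and $\phi$, and let $s$ be a complex variable. For
$w=w_1\cdots w_N$ put $a_i=s-uw_i$. The \emph{continuant} $K(w)$ is the numerator
of the continued fraction $a_1-1/(a_2-1/(\cdots-1/a_N))$. Equivalently, it is the
determinant of the tridiagonal matrix with diagonal $a_1,\dots,a_N$ and
neighboring entries $-1$. For the empty word we set $K(w)=1$ and
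$K({}^-w)=K(w^-)=0$. We also put
\[M(w)=\begin{pmatrix}a_1&-1\\1&0\end{pmatrix}\cdots
\begin{pmatrix}a_N&-1\\1&0\end{pmatrix}.\]
For $N\ge3$, let $H_w$ be the Hermitian matrix indexed by $\ZZ/N\ZZ$ whose only
nonzero entries are $H_{ii}=uw_i$ and
$H_{i,i+1}=\overline{H_{i+1,i}}=\ee^{\ii\phi/N}$. Let $P_w(s)=\det(s-H_w)$, and
let
\[\Omega=\{s\in\mathbb C: |s|\ge u/20\text{ and }|s-u|\ge u/20\}.\]

\begin{prop}\label{prop basic}\leavevmode
\begin{itemize}
\item[(a)] We have $K(w)=K(\tilde w)$, and $K(w_0w)=(s-uw_0)K(w)-K({}^-w)$ for
each letter $w_0$.
\item[(b)] The first row of $M(w)$ is $(K(w),-K(w^-))$ and its lower left entry is
$K({}^-w)$. If $N\ge2$, its lower right entry is $-K({}^-w^-)$.
\item[(c)] We have $P_w=\tr M(w)-2\cos\phi$. In particular $P_w$ is unchanged when
$w$ is rotated or reversed.
\item[(d)] The polynomial $P_w$ has $|w|_0$ roots in $[-2,2]$ and $|w|_1$ roots in
$[u-2,u+2]$.
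\item[(e)] On $\Omega$ we have $K(w)\ne0$, and both $|K({}^-w)|$ and $|K(w^-)|$
are at most $|K(w)|/9$.
\end{itemize}
\end{prop}

\begin{proof}
Parts (a) and (c) follow by expanding the determinants, and (b) follows from (a)
by induction. Part (d) holds because the off-diagonal part of $H_w$ has norm at
most $2$. On $\Omega$ all $|a_i|$ are at least $10$, so (e) follows from (a) by
induction.
\end{proof}

We write $\Sigma(w)$ for the sum of the roots of $P_w$ that lie in $[u-2,u+2]$.

\section{A theorem on continuants}\label{sect roots}

In this section we determine how $\Sigma(w)$ changes under a local replacement.

\begin{definition}
A \emph{window} is a word of the form $0\,\tilde v\,01\,v\,1$, or the reversal of
such a word. The \emph{exchange} in a window interchanges its two middle letters.
\end{definition}

In a window, the words read outwards from the middle pair agree for $|v|$ letters
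and then differ. The window has $n_0=2|v|_0+2$ zeros and $n_1=2|v|_1+2$ ones. Both
numbers are even, and its length is $n=n_0+n_1\ge4$. The next lemma shows that the
effect of the exchange on $P_w$ does not depend on $v$.

\begin{lem}\label{lem identity}
Let $w=0\,\tilde v\,01\,v\,1\,y$ and $w'=0\,\tilde v\,10\,v\,1\,y$. Then
\[P_{w'}-P_w=u\bigl(uK(y)+K({}^-y)-K(y^-)\bigr).\]
\end{lem}

\begin{proof}
Let $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Direct
multiplication gives
\[M(10)-M(01)=uJ,\qquad M(0)JM(0)=M(1)JM(1)=J,\qquad
M(0)JM(1)=\begin{pmatrix}u&1\\1&0\end{pmatrix}.\]
The second identity implies $M(\tilde v)JM(v)=J$. Hence
$M(w')-M(w)=u\left(\begin{smallmatrix}u&1\\1&0\end{smallmatrix}\right)M(y)$, and
we take the trace.
\end{proof}

\begin{thm}\label{thm roots}
Let $w$ and $w'$ be as in Lemma \ref{lem identity}, and suppose that
$n_0,n_1\ge n/3$. Then, for every word $y$ and every $\phi$,
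\[\Sigma(w')-\Sigma(w)\ge(12u)^{-n}.\]
\end{thm}

\begin{proof}
We study the real rational function $f=P_{w'}/P_w-1$.

\smallskip
\noindent\textbf{Step 1: the size of $f$.}
Let $s\in\Omega$. By Proposition \ref{prop basic}(a) and (e), putting a letter
$w_0$ in front of a word multiplies its continuant by $(s-uw_0)(1+\delta)$ with
$|\delta|\le1/90$. So $K(w)$ is $s^{n_0}(s-u)^{n_1}K(y)$ times $n$ such factors
$1+\delta$. Next, $P_w=K(w)-K({}^-w^-)-2\cos\phi$ equals $K(w)(1+\delta)$ with
$|\delta|\le1/81+2/9^4<1/70$. Finally, Lemma \ref{lem identity} gives
$P_{w'}-P_w=u^2K(y)(1+\delta)$ with $|\delta|\le2/(9u)$. Each of these $n+2$
factors has a principal logarithm of modulus at most $1/69$. Therefore
\begin{equation}\label{eq f}
f(s)=\frac{u^2\,\ee^{\eta(s)}}{s^{n_0}(s-u)^{n_1}},\qquad|\eta(s)|\le\frac n{40}
\qquad(s\in\Omega),
\end{equation}
where $\eta$ is continuous on $\Omega$ and real for real $s$.

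Since $n_1$ is even, $f$ is positive on the interval $I=[u/20,19u/20]$. On each of
the two circles that bound $\Omega$, one of $|s|$ and $|s-u|$ equals $u/20$ and
the other is at most $21u/20$. As $n_0,n_1\ge n/3$, we have on these circles
\[|s|^{n_0}|s-u|^{n_1}\le(u/2)^n\,(0.1\cdot2.1^2)^{n/3}<(u/2)^n\,0.77^n.\]
Since $0.77\,\ee^{1/20}<1$, it follows from \eqref{eq f} that $|f|>f(u/2)$ on both
circles. Hence the minimum $t_*$ of $f$ on $I$ is attained at an interior point
$s_*$, and $|f|>t_*$ on the circles.

\smallskip
\noindent\textbf{Step 2: a path on which $f$ is real.}
The function $f-t_*$ vanishes at $s_*$ to an even order $j\ge2$, with a positive
leading coefficient. So there is an arc that leaves $s_*$ at the angle $\pi/j$,
along which $f$ is real and decreasing. A nonconstant rational function is a
branched covering of the sphere. Hence this arc continues to a piecewise smooth
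path $s(t)$, $0<t\le t_*$, with $s(t_*)=s_*$ and $f(s(t))=t$.

We claim that for $t<t_*$ the path stays in the interior of
$\Omega^+=\Omega\cap\{\im s\ge0\}$. It cannot meet the circles or $I$, because
$|f|\ge t_*$ there. On $\Omega^+$ the function
\[A(s)=-n_0\arg s-n_1\arg(s-u)+\im\eta(s),\]
with both arguments in $[0,\pi]$, is a continuous argument of $f$. It is therefore
constant along the path, as long as the path remains in $\Omega^+$, and its value
is $A(s_*)=-n_1\pi$. On the two real half-lines in $\Omega^+$ we have $A=0$ and
$A=-n\pi$, so the path cannot meet these either. This proves the claim. By
\eqref{eq f}, $s(t)\to\infty$ as $t\to0$.

\smallskip
\noindent\textbf{Step 3: the sum of the roots.}
Let $s_i$ and $s_i'$ be the roots of $P_w$ and $P_{w'}$, which are real. On the
upper half-plane put
\[G(s)=\sum_i\log(s-s_i')-\sum_i\log(s-s_i),\]
with principal logarithms. Then $\ee^G=1+f$ and $G\to0$ at infinity. Hence
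$G(s)=O(|s|^{-4})$ at infinity, and $G(s(t))=\log(1+t)$. By Cauchy's theorem, the
integral of $G$ along the path from $s_*$ to $\infty$ equals the integral of its
boundary values along $[s_*,+\infty)$. There
\[\im G(x)=\pi\bigl(\#\{i:s_i'>x\}-\#\{i:s_i>x\}\bigr).\]
Both polynomials have exactly $|w|_1$ roots to the right of $s_*$, so the
imaginary part of the integral is $\pi(\Sigma(w')-\Sigma(w))$. Now integrate by
parts along the path. The boundary terms vanish, since $\im s_*=0$ and
$t\,|s(t)|\to0$ as $t\to0$. We obtain
\begin{equation}\label{eq integral}
\Sigma(w')-\Sigma(w)=\frac1\pi\int_0^{t_*}\frac{\im s(t)}{1+t}\,dt.
\end{equation}
The integrand is positive.

\smallskip
\noindent\textbf{Step 4: the lower bound.}
Let $t_0=u^2(12u)^{-n}<1$. By \eqref{eq f}, we have $|f|\ge t_0$ at all points of
$\Omega$ with $|s|\le10u$. Thus $t_0\le t_*$, and $s=s(t)$ satisfies $|s|>10u$ for
$t<t_0$. For such $t$, the arguments of $s$ and $s-u$ differ by less than $0.11$.
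The equation $A(s)=-n_1\pi$ then shows that $\arg s$ is within $0.14$ of
$\pi n_1/n\in[\pi/3,2\pi/3]$. Hence $\im s(t)\ge7u$ for $t<t_0$, and
\eqref{eq integral} is at least $7ut_0/(2\pi)\ge(12u)^{-n}$.
\end{proof}

\section{Ion configurations}\label{sect ions}

From now on $d\ge2$ is fixed and $U\ge U_d\ge200d$. We shall increase $U_d$
finitely many times. Unless stated otherwise, the constants in $O(\cdot)$ depend
only on $d$. We write $\be_1,\dots,\be_d$ for the unit vectors, and we put
$(\tau_xW)_y=W_{x+y}$ and
\[B_r=\{y\in\ZZ^d:|y_1|+\dots+|y_d|\le r\},\qquad Q_r=\ZZ^d\cap[-r,r]^d.\]

\subsection{The energy as a sum over walks}
The following expansion is well known \cite{GJL,Le}. We recall the proof because
we need it for complex hopping amplitudes.

\begin{lem}\label{lem walks}
Let $T$ be a finite Hermitian matrix with zero diagonal and
$\sum_y|T_{xy}|\le2d$ for all $x$. Let $W$ be a diagonal matrix with entries
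$W_x\in\{0,1\}$ and trace $|W|$. The sum of the $|W|$ lowest eigenvalues of
$-T-UW$ is
\[-U|W|+\sum_{\ell\ge2}\frac{U^{1-\ell}}{\ell}\sum_{x_1,\dots,x_\ell}
(-1)^m\binom{\ell-2}{m-1}T_{x_1x_2}T_{x_2x_3}\cdots T_{x_\ell x_1},\]
where $m=W_{x_1}+\dots+W_{x_\ell}$, and the binomial coefficient is zero for
$m=0$ and $m=\ell$.
\end{lem}

\begin{proof}
The circle $|z+U|=U/2$ encloses exactly these eigenvalues, and on it
$\|(z+UW)^{-1}T\|\le4d/U<1$. By the argument principle and integration by parts,
their sum is
\[-U|W|-\frac1{2\pi\ii}\oint\tr\log\bigl(1+(z+UW)^{-1}T\bigr)\,dz.\]
Expand the logarithm. For $\ell\ge2$, the residue of $(z+U)^{-m}z^{m-\ell}$ at
$-U$ is $(-1)^{\ell+m}\binom{\ell-2}{m-1}U^{1-\ell}$.
\end{proof}

For $W\in\{0,1\}^{\ZZ^d}$ define
\[\Phi(W)=-UW_0+\sum_{\ell\ge2}\Phi_\ell(W),\qquad
\Phi_\ell(W)=\frac{U^{1-\ell}}\ell\sum(-1)^m\binom{\ell-2}{m-1},\]
where the last sum runs over the closed nearest neighbor walks of length $\ell$
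in $\ZZ^d$ that start at $0$. Only even $\ell$ contribute. The function
$\Phi_\ell$ depends only on the restriction of $W$ to $B_{\ell/2}$. It is
invariant under the reflections $x_j\mapsto-x_j$ and under $W\mapsto1-W$.
Moreover,
\begin{equation}\label{eq tail}
\|\Phi_\ell\|_\infty\le U(4d/U)^\ell,\qquad\text{and so}\qquad
\sum_{\ell\ge6}\ell^{d+2}\|\Phi_\ell\|_\infty=O(U^{-5}).
\end{equation}

For an $L$-periodic $W$ put $\cE(W)=\sum_{x\in\Lambda}\Phi(\tau_xW)$. A closed
walk on $\Lambda$ that does not lift to a closed walk on $\ZZ^d$ has length at
least $L$. So Lemma \ref{lem walks} gives
\begin{equation}\label{eq winding}
|E(W)-\cE(W)|\le L^d\sum_{\ell\ge L}U(4d/U)^\ell=O(U^{-4}),
\end{equation}
uniformly in $L\ge5$. In particular $E(\PP)=\int\Phi\,d\PP$ for every state $\PP$.

\begin{definition}
A \emph{defect} of $W$ is a pair of neighboring ions, a unit square with four
empty corners, or a set of three consecutive empty sites on a line parallel to
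an axis. If $W$ is $L$-periodic, then $D(W)$ is the number of its defects modulo
$L\ZZ^d$.
\end{definition}

\begin{lem}\label{lem fourth}
There are constants $\alpha$ and $\beta=-U-2d/U+O(U^{-3})$, depending only on $d$
and $U$, such that every $L$-periodic $W$ satisfies
\[-U|W|+\sum_{x\in\Lambda}(\Phi_2+\Phi_4)(\tau_xW)\ \ge\
\alpha L^d+\beta|W|+4U^{-3}D(W),\]
with equality if $D(W)=0$.
\end{lem}

\begin{proof}
All counts are modulo $L\ZZ^d$. Let $D_1,D_2,D_3$ be the numbers of defects of the
three kinds, in the order of the definition. Each bond with exactly one ion
contributes $-1/U$ to the sum of the terms $\Phi_2$, so this sum is
$(-2d|W|+2D_1)/U$.

A closed walk $x_1,x_2,x_3,x_4$ contributes $0$, $-\frac14U^{-3}$ or
$\frac12U^{-3}$ when $m=0$, $1$ or $2$. If it does not pass between two
neighboring ions, then its contribution is therefore
\[U^{-3}\bigl(-m/4+W_{x_1}W_{x_3}+W_{x_2}W_{x_4}\bigr).\]
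There are $O(D_1)$ other walks. Let $N'$ and $N''$ be the numbers of unordered
pairs of ions at Euclidean distance $\sqrt2$ and $2$. Such pairs are joined by two
walks and by one walk of length two, respectively. Summing over all walks, we see
that the terms $\Phi_4$ add up to
\[U^{-3}\bigl(b_d|W|+16N'+4N''+O(D_1)\bigr),\]
where $b_d$ depends only on $d$.

Consider a unit square with $j$ ions, no two of them neighbors. It contains $j-1$
pairs at distance $\sqrt2$ if $j\ge1$, and none if $j=0$. The same holds for three
consecutive sites and pairs at distance $2$. Hence
\[N'=\binom d2\bigl(4|W|-L^d\bigr)+D_2+O(D_1),\qquad
N''=d\bigl(3|W|-L^d\bigr)+D_3+O(D_1).\]
So the left side in the lemma is
\[\alpha L^d+\beta|W|+\bigl(2U^{-1}+O(U^{-3})\bigr)D_1+16U^{-3}D_2+4U^{-3}D_3.
\qedhere\]
\end{proof}

\subsection{Words of layered configurations}
For a bi-infinite word $w$, the \emph{layered configuration} $\widehat w$ is given
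by $\widehat w_x=w_{x_1+\dots+x_d}$. We identify a cyclic word with its periodic
extension. A word is \emph{admissible} if it contains neither $11$ nor $000$. In
that case $\widehat w$ has no defects. An admissible cyclic word is a
concatenation of blocks $01$ and $001$, so its density $|w|_1/|w|$ lies in
$[1/3,1/2]$.

A bi-infinite word is \emph{balanced} if the numbers of ones in any two factors
of equal length differ by at most one. A factor of $c^{\rho,\theta}$ of length $j$
has $\lfloor j\rho\rfloor$ or $\lceil j\rho\rceil$ ones. So this word is
balanced, and it is admissible for $1/3\le\rho\le1/2$. We use two classical
results. Part (a) is due to Morse and Hedlund \cite{MH}, see also
\cite[Chapter 2]{Lo}, and part (b) is the main theorem of \cite{Re}.

\begin{thm}\label{thm words}\leavevmode
\begin{itemize}
\item[(a)] The balanced periodic words of density $\rho$ are the words
$c^{\rho,\theta}$, and they are shifts of one another. The ergodic shift invariant
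probability measures carried by balanced words are the measures $\St_\rho$.
\item[(b)] A bi-infinite word is balanced if and only if it contains no window.
\end{itemize}
\end{thm}

\begin{lem}\label{lem window}
Every window in an admissible cyclic word $w$ has length $n\le|w|$ and satisfies
$n_0,n_1\ge n/3$. The exchange in it produces an admissible cyclic word.
\end{lem}

\begin{proof}
By symmetry, let the window be $0\,\tilde v\,01\,v\,1$. Write $w=01z$, starting at
the middle pair. Reading outwards from this pair we see $z01\cdots$ on the right
and $\tilde z10\cdots$ on the left. At the first difference, the letter on the
right must be $1$. Hence $z\ne\tilde z$, and the first difference occurs in the
first half of $z$. Thus $z=v\,1\,y\,0\,\tilde v$ for some $y$, and $n\le|w|$.

Both $1v1$ and $0\tilde v0$ are admissible. So $v$ begins with $01$ and ends with
$10$, and $|v|_1+1\le|v|_0\le2|v|_1$. This gives $n_1\le n_0\le2n_1$. The exchange
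replaces the factor $100101$ by $101001$, which preserves admissibility.
\end{proof}

\begin{example}
Two exchanges turn the following admissible word of density $3/7$ into the square
of the Christoffel word $0010101$. The first has $v=010$ and the second has
$v=01010$.
\[0010\,\underline{01}\,01010101\ \longrightarrow\ 001010\,\underline{01}\,010101
\ \longrightarrow\ 0010101\,0010101\]
\end{example}

For a cyclic word $w$ of length $N$ put
\[\ve(w)=\sum_{i=1}^N\Phi(\tau_{i\be_1}\widehat w),\qquad
R(w)=\sum_{i=1}^N\sum_{\ell\ge6}\Phi_\ell(\tau_{i\be_1}\widehat w).\]
If $w$ is balanced of density $\rho$, then $\ve(w)=Ne(\rho)$. If $w$ is
admissible, then Lemma \ref{lem fourth} gives
\begin{equation}\label{eq eps R}
\ve(w)=\alpha N+\beta|w|_1+R(w).
\end{equation}
The term $\Phi_\ell(\tau_{i\be_1}\widehat w)$ depends only on the letters within
distance $\ell/2$ of the position $i$. By \eqref{eq tail}, inserting one letter
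into $w$ therefore changes $R(w)$ by $O(U^{-5})$. For the same reason,
$\ve(ww')=\ve(w)+\ve(w')+O(1)$.

For $N\ge3$ and a complex number $\gamma$ with $|\gamma|\le d$, let
$\ve_\gamma(w)$ be the sum of the $|w|_1$ lowest eigenvalues of
\[\psi\mapsto-\gamma\psi(i+1)-\bar\gamma\psi(i-1)-Uw_i\psi(i)
\qquad\text{on }\ell^2(\ZZ/N\ZZ).\]
Put $\gamma(k)=\ee^{\ii k_1}+\dots+\ee^{\ii k_d}$. Then
\begin{equation}\label{eq fibres}
\ve(w)=\int_{[0,2\pi]^d}\ve_{\gamma(k)}(w)\,\frac{dk}{(2\pi)^d},\qquad
E(\widehat w)=\frac1N\sum_{k\in\frac{2\pi}N\{1,\dots,N\}^d}\ve_{\gamma(k)}(w),
\end{equation}
where $E$ is taken on the torus of side $N$. To see this, apply Lemma
\ref{lem walks} to $\ve_{\gamma(k)}(w)$ and multiply out the factors $\gamma(k)$
and $\overline{\gamma(k)}$. We obtain a sum over walks in $\ZZ^d$, in which a walk
with displacement $z$ has the additional weight $\ee^{\ii k\cdot z}$. The integral
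selects the walks with $z=0$, and the sum selects those with $z\in N\ZZ^d$.

\subsection{A theorem on the energy of a layered configuration}

\begin{thm}\label{thm layered}
Let $w$ be an admissible cyclic word, and let $w'$ arise from it by the exchange
in a window of length $n$. Then
\[\ve_\gamma(w)-\ve_\gamma(w')\ge\frac{|\gamma|^{n+1}}{(12U)^n}
\quad\text{for }|\gamma|\le d,\qquad\text{and}\qquad
\ve(w)-\ve(w')\ge\frac1{(12U)^n}.\]
Every admissible cyclic word can be made balanced by finitely many exchanges.
\end{thm}

\begin{proof}
The first inequality is trivial for $\gamma=0$. Otherwise
$\ve_\gamma(w)=-|\gamma|\,\Sigma(w)$, with $u=U/|\gamma|\ge200$ and
$\phi=|w|\arg\gamma$. By Lemma \ref{lem window} and Proposition
\ref{prop basic}(c), we may rotate and reverse $w$ so that Theorem
\ref{thm roots} applies. This gives the first inequality. The second follows from
\eqref{eq fibres}, since the mean of $|\gamma(k)|^2$ is $d$, and so the mean of
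$|\gamma(k)|^{n+1}$ is at least $1$.

Exchanges preserve admissibility and strictly decrease $\ve$. Hence every sequence
of exchanges ends in a word without windows, which is balanced by Theorem
\ref{thm words}(b).
\end{proof}

The theorem determines the shape of the function $e$.

\begin{cor}\label{cor e}
On the interval $[1/3,1/2]$ the following hold.
\begin{itemize}
\item[(a)] We have $e(\rho)=\alpha+\beta\rho+g(\rho)$, where $g$ and its Lipschitz
constant are $O(U^{-5})$.
\item[(b)] An admissible cyclic word $w$ of density $\rho$ has
$\ve(w)\ge|w|e(\rho)$.
\item[(c)] The function $e$ is strictly convex. At each reduced fraction
$p/q\in(1/3,1/2)$, its derivative jumps by at least $q(12U)^{-2q}$.
\item[(d)] The function $e$ is differentiable at each irrational point, and its
derivatives at these points form a set of Hausdorff dimension zero.
\end{itemize}
\end{cor}

\begin{proof}
(a) Let $g_\ell(\rho)=\int\Phi_\ell(\widehat w)\,d\St_\rho(w)$. The value of
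$\Phi_\ell$ on the layered configuration of $c^{\rho,\theta}$ is determined by the
integers $\lfloor i\rho+\theta\rfloor$ with $-\ell/2-1\le i\le\ell/2$. When $\rho$
is replaced by $\rho'$, the $i$-th of these changes with probability at most
$|i||\rho-\rho'|$. So $g_\ell$ has Lipschitz constant at most
$2\ell^2\|\Phi_\ell\|_\infty$. Put $g=\sum_{\ell\ge6}g_\ell$. The bounds follow
from \eqref{eq tail}. The formula follows from \eqref{eq eps R} for rational
$\rho$, and then by continuity for all $\rho$.

(b) This is immediate from Theorem \ref{thm layered}.

(c) For a cyclic word $w$ put
\[\Psi(w)=\sum_{i=1}^{|w|}|w_{i+1}+\dots+w_{i+q}-p|,\qquad
F(w)=\ve(w)-\kappa\Psi(w),\qquad\kappa=\tfrac12(12U)^{-2q}.\]
An exchange affects at most two of the sums $w_{i+1}+\dots+w_{i+q}$, namely those
that end or begin between the two middle letters, and it changes each of them by
at most $1$. If $|v|\ge q-1$, it interchanges the values of these two sums, so
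$\Psi$ does not change. If $|v|\le q-2$, then $n\le2q$, and $\ve$ drops by at
least $2\kappa$. Thus no exchange in an admissible word increases $F$. Hence the
balanced word minimizes $F$ among the admissible words of given length and
density.

In a balanced word of density $\rho$, the sums are either all at least $p$ or all
at most $p$. For such a word $F(w)=|w|\,e_\kappa(\rho)$, where
\[e_\kappa(\rho)=e(\rho)-\kappa|q\rho-p|.\]
Let $c_1,c_2$ be balanced words of the same length and of densities
$\rho_1,\rho_2\in[1/3,1/2]$, rotated so that they end in $1$. Then $c_1^jc_2^j$ is
admissible of density $(\rho_1+\rho_2)/2$, and
$F(c_1^jc_2^j)-jF(c_1)-jF(c_2)$ stays bounded as $j\to\infty$. Therefore
$e_\kappa$ is midpoint convex on the rationals. Being continuous, it is convex. So
$e$ is convex, and its derivative jumps by at least $2\kappa q$ at $p/q$. As the
rationals are dense, $e$ is strictly convex.

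(d) The $\ell+2$ points $-i\rho$ modulo $1$, with $-\ell/2-1\le i\le\ell/2$, cut
the circle of values of $\theta$ into arcs on which the integrand of $g_\ell$ is
constant. As long as $\rho$ does not cross a fraction of denominator at most
$\ell+1$, these points keep their cyclic order, each arc keeps its word, and the
lengths of the arcs are affine in $\rho$. So $g_\ell$ is affine between
consecutive such fractions.

Given $N\ge6$, the irrational points are thus covered by at most $(N+1)^2$ open
intervals on which all $g_\ell$ with $\ell\le N$ are affine. On each of them, the
one-sided derivatives of $e$ lie in an interval of length
$4\sum_{\ell>N}\ell^2\|\Phi_\ell\|_\infty$. This length decays exponentially in
$N$, which proves both claims.
\end{proof}

\section{Proof of Conjecture \ref{conj}}\label{sect proof}

We now compare an arbitrary configuration with the layered ones. The conjecture
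will follow from a more general inequality, Theorem \ref{thm key}.

\subsection{A preparatory lemma}
A configuration without defects is layered, and this is true locally.

\begin{lem}\label{lem rigid}
Suppose that $W\in\{0,1\}^{\ZZ^d}$ has no defect inside $Q_{r+2}$. Then there is
$\sigma\in\mathcal D$ such that $W_y=W_{(\sigma\cdot y)\be_1}$ for all $y\in B_r$.
If $W$ has no defect at all, then one $\sigma$ works for all $y\in\ZZ^d$.
\end{lem}

\begin{proof}
Call a bond \emph{vacant} if both of its ends are empty. For
$\sigma\in\{\pm1\}^d$, say that an empty site $x$ has \emph{type} $\sigma$ if its
empty neighbors are exactly the $d$ sites $x+\sigma_j\be_j$. A site has at most
one type.

First we show that the ends of a vacant bond in $Q_{r+1}$ have opposite types. Let
the ends be $x$ and $y=x+\sigma_i\be_i$. Then $x-\sigma_i\be_i$ and
$y+\sigma_i\be_i$ are occupied, since there are no three empty sites in a row. Let
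$j\ne i$. Since no unit square is empty and no two ions are neighbors, exactly one
of $x+\be_j$ and $y+\be_j$ is occupied. Likewise, exactly one of $x-\be_j$ and
$y-\be_j$ is occupied. These two ions are not both next to the same end of the
bond, or the other end would be the middle of three empty sites. So there is a
sign $\sigma_j$ such that the ions are at $x-\sigma_j\be_j$ and
$y+\sigma_j\be_j$. Thus $x$ has type $\sigma$ and $y$ has type $-\sigma$.

Next let $x\in Q_{r+1}$ have type $\sigma$, and consider the \emph{wall}
\[\{z\in Q_{r+1}:\sigma\cdot(z-x)\in\{0,1\}\}.\]
We claim that the sites of its lower level have type $\sigma$ and those of its
upper level have type $-\sigma$. Let $y\ne z$ be two sites of the wall. If $y$ is
on the lower level, then $\sigma\cdot(z-y)\ge0$, so $\sigma_j(z_j-y_j)>0$ for some
$j$. Then $y+\sigma_j\be_j$ is in the wall and is closer to $z$. If $y$ is on the
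upper level, the same holds for some $y-\sigma_j\be_j$. Hence $x$ is joined to
each $z$ by a path in the wall. By the first paragraph and induction along the
path, its bonds are vacant and the types alternate. This proves the claim.

Now let $x,x'\in B_r$ have types $\sigma,\sigma'$, and suppose that
$\sigma'\ne\pm\sigma$. Choose $i$ and $j$ with $\sigma'_i=\sigma_i$ and
$\sigma'_j=-\sigma_j$. There are integers $a$ and $b$ with
\[a+b=\sigma\cdot x,\qquad a-b\in\{\sigma'\cdot x',\ \sigma'\cdot x'+1\},\]
and they satisfy $|a|,|b|\le r+1$. The site $a\sigma_i\be_i+b\sigma_j\be_j$ lies
in both walls, so it has two different types. This is a contradiction. Hence there
is $\sigma\in\mathcal D$ such that all types that occur in $B_r$ are $\pm\sigma$.

Call $\sigma\cdot y$ the level of $y$. Each bond joins two consecutive levels. If
a bond in $B_r$ is vacant, then its lower end has type $\sigma$, and by the claim
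all bonds in $B_r$ between the same two levels are vacant. The value of $W$ stays
the same across a vacant bond and changes across any other bond. Following a path
in $B_r$ from $0$ to $y$, we see that the parity of $W_y-W_0$ depends only on the
level of $y$. The site $(\sigma\cdot y)\be_1$ lies in $B_r$ and has the same level
as $y$, so the first assertion follows. The second follows by letting
$r\to\infty$, since $\mathcal D$ is finite.
\end{proof}

\subsection{Main result}

\begin{thm}\label{thm key}
Let $e'_+(1/3)\le\mu\le e'_-(1/2)$, and let $e^*$ be the minimum of
$e(\rho)-\mu\rho$ on $[1/3,1/2]$. Then every $L$-periodic configuration $W$, of
any density, satisfies
\[\cE(W)-\mu|W|\ \ge\ e^*L^d+3U^{-3}D(W).\]
\end{thm}

\begin{proof}
By Corollary \ref{cor e}(a), the numbers $\lambda=\mu-\beta$ and $g^*=e^*-\alpha$
are $O(U^{-5})$. By Corollary \ref{cor e}(b) and \eqref{eq eps R}, every
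admissible cyclic word $w$ satisfies
\begin{equation}\label{eq admissible}
R(w)-\lambda|w|_1\ge g^*|w|.
\end{equation}

Let $w$ be an arbitrary cyclic word, with $j(w)$ occurrences of $11$ and $000$ in
total. Insert a $0$ into each occurrence of $11$, and insert a $1$ in front of the
middle letter of each occurrence of $000$. These $j(w)$ insertions produce an
admissible word. Each of them changes each term of \eqref{eq admissible} by
$O(U^{-5})$. Hence
\begin{equation}\label{eq line}
R(w)-\lambda|w|_1\ge g^*|w|-O(U^{-5})\,j(w).
\end{equation}

For $x\in\Lambda$, let $w^x$ be the word with letters $w^x_i=W_{x+i\be_1}$. Let
$\ell\ge6$ be even, and suppose that $x+Q_\ell$ contains no defect. By Lemma
\ref{lem rigid}, the configuration $\tau_xW$ agrees on $B_{\ell/2}$ with an image
of $\widehat{w^x}$ under coordinate reflections. Since $\Phi_\ell$ is invariant
under these reflections, we have
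\[\Phi_\ell(\tau_xW)=\Phi_\ell(\widehat{w^x}),\]
whichever direction the layers have near $x$. At most $(2\ell+1)^dD(W)$ sites
$x\in\Lambda$ have a defect in $x+Q_\ell$. So \eqref{eq tail} gives
\[\sum_{x\in\Lambda}\sum_{\ell\ge6}\Phi_\ell(\tau_xW)
=\sum_wR(w)+O(U^{-5})\,D(W),\]
where $w$ runs over the cyclic words on the $L^{d-1}$ lines of $\Lambda$ in the
direction $\be_1$. These words satisfy $\sum_w|w|_1=|W|$ and
$\sum_wj(w)\le D(W)$. Summing \eqref{eq line} over them and adding Lemma
\ref{lem fourth}, we get
\[\cE(W)-\mu|W|\ge(\alpha+g^*)L^d+\bigl(4U^{-3}-O(U^{-5})\bigr)D(W).\]
This proves the theorem once $U_d$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\rho\le1/2$. Since $e$ is convex, we can choose $\mu$ in
Theorem \ref{thm key} such that $e^*=e(\rho)-\mu\rho$. Let $W$ have density
$\rho$. If $W$ has a defect, then Theorem \ref{thm key} and \eqref{eq winding}
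give
\[E(W)\ge L^de(\rho)+3U^{-3}-O(U^{-4}).\]
The balanced layers of density $\rho$ are $L$-periodic, and their energy is
$L^de(\rho)+O(U^{-4})$. So, for $U_d$ large enough, a ground state $W$ has no
defect.

By Lemma \ref{lem rigid} we may then assume, after coordinate reflections, that
$W=\widehat w$ for an admissible cyclic word $w$ of length $L$. If $w$ is not
balanced, then it contains a window. By Theorem \ref{thm layered}, the exchange
does not increase any term of the sum in \eqref{eq fibres}, and it strictly
decreases the term with $\gamma(k)=d$. This is impossible for a ground state.
Thus $w$ is balanced, and $W$ is of the form \eqref{eq layers} by Theorem
\ref{thm words}(a). All configurations \eqref{eq layers} of density $\rho$ are
related by translations and reflections, so all of them are ground states.

Now let $\rho>1/2$. The quantity $\cE(W)+U|W|$ is invariant under $W\mapsto1-W$.
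So the first paragraph of the proof, applied to $1-W$, shows that $1-W$ has no
defect when $W$ is a ground state. Lemma \ref{lem walks} gives
\[\ve_\gamma(1-w)+U|w|_0=\ve_{-\gamma}(w)+U|w|_1.\]
Hence the second paragraph also applies to $1-W$. The complement of a balanced
word is balanced, and the proof is complete.
\end{proof}

\subsection{The devil's staircase}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\mu$ and $e^*$ be as in Theorem \ref{thm key}, and let $\PP$ be a state.
Apply that theorem to the periodic extension of $W|_{[0,L)^d}$, take the
expectation, divide by $L^d$ and let $L\to\infty$. This gives
\begin{equation}\label{eq state}
E(\PP)-\mu\rho(\PP)\ge e^*+3U^{-3}D(\PP),
\end{equation}
where $D(\PP)$ is the expected number of defects per site. By strict convexity,
the minimum $e^*$ is attained at a unique $\rho\in[1/3,1/2]$, and every
$\rho\in[1/3,1/2]$ arises from some $\mu$. The states $\St_\rho^\sigma$ satisfy
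$E-\mu\rho=e^*$. We show that every state $\PP$ with $E(\PP)-\mu\rho(\PP)=e^*$ is
a convex combination of them.

By \eqref{eq state}, $W$ has almost surely no defect. By Lemma \ref{lem rigid},
it then has the form $W_x=w_{\sigma\cdot x}$, where $w$ is the word on the first
axis. The law $\QQ$ of $w$ is shift invariant and carried by admissible words,
and
\begin{equation}\label{eq Q}
\int\bigl(\Phi(\widehat w)-\mu w_0\bigr)\,d\QQ=e^*.
\end{equation}

Suppose that some window, of length $n$, has probability $\pi_0>0$ under $\QQ$.
In this paragraph the bounded error terms may depend on $n$ and $U$, but not on
$N$. From $w_1\cdots w_N$ take the letters after the first $1$, up to and
including the last $1$. They form an admissible cyclic word $z$ of length
$N-O(1)$. By \eqref{eq Q}, the expectation of $\ve(z)-\mu|z|_1$ is $Ne^*+O(1)$.
The expected number of occurrences of the window in $z$ is at least
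$\pi_0N-O(1)$, and a proportion $1/n$ of them can be chosen pairwise disjoint.
Perform these exchanges one after another. By Theorem \ref{thm layered} and
Corollary \ref{cor e}(b), the same expectation is at least
\[Ne^*+\frac{\pi_0N}{n(12U)^n}-O(1).\]
This is a contradiction for large $N$.

Thus $\QQ$ is carried by words without windows. By Theorem \ref{thm words}, its
ergodic components are measures $\St_{\rho'}$ with $\rho'\in[1/3,1/2]$. By
\eqref{eq Q} and the uniqueness of $\rho$, we conclude that $\QQ=\St_\rho$. Now
split $\PP$ according to the first $\sigma\in\mathcal D$, in some fixed order, for
which $W$ is a function of $\sigma\cdot x$. Each nonzero part is translation
invariant. Its law on the first axis is absolutely continuous with respect to the
ergodic measure $\St_\rho$, and so it is a multiple of $\St_\rho$. Hence this part
is a multiple of $\St_\rho^\sigma$.

This proves (a) for $\rho\le1/2$, and it determines the minimizing states for
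$e'_+(1/3)\le\mu\le e'_-(1/2)$. The quantity $E(\PP)+U\rho(\PP)$ is invariant
under $W\mapsto1-W$, which gives the corresponding statements for $\rho\ge1/2$.

The function $e(\rho)+U\rho$ is symmetric about $1/2$. On $[1/3,1/2]$ its slopes
are $-2d/U+O(U^{-3})<0$, by Lemma \ref{lem fourth} and Corollary \ref{cor e}(a).
So $e$ is strictly convex on all of $[1/3,2/3]$, and it has a corner at $1/2$. For
both $\mu=e'_-(1/2)$ and $\mu=e'_+(1/2)$, the only minimizing state is the
checkerboard state $\St_{1/2}^\sigma$. Since $E(\PP)-\mu\rho(\PP)$ is affine in
$\mu$, the same holds for all $\mu$ in between.

Therefore $\rho(\mu)$ is always the unique minimizer of $e(\rho)-\mu\rho$ on
$[1/3,2/3]$, and (b) follows. For $1/3<\rho<2/3$, we have $\rho(\mu)=\rho$ exactly
when $e'_-(\rho)\le\mu\le e'_+(\rho)$. So (c) follows from Corollary
\ref{cor e}(c) and (d), the corner at $1/2$, and the symmetry.
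\end{proof}

\end{document}
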